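\documentclass[twoside,a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
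\newcommand{\sU}{\mathsf U}
\newcommand{\sS}{\mathsf S}
\newcommand{\sV}{\mathsf V}
\newcommand{\sA}{\mathsf A}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}

\title[Cohomology and center over arbitrary base rings]{Cohomology and center of enveloping algebras\\ over arbitrary base rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a split reductive group \(G\) over \(\Z\) and any commutative ring \(R\), we extend the Harish-Chandra isomorphism to an isomorphism of graded algebras
\[
\rH^*(G_R,U_R(\fg_R))\simeq\Ext^*_{\cH_R}(\Sym_R\fh_R,\Sym_R\fh_R),
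\]
where \(\cH_R\) is the nil-Hecke algebra of the dot action. We also determine the whole center of \(U_R(\fg_R)\), for every \(G\) and every \(R\). The torsion index of the Langlands dual group gives exact criteria for vanishing of the higher cohomology, for base change of invariants and, in odd characteristic, for Veldkamp's description of the center.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Harish-Chandra described the center of the enveloping algebra of a complex reductive Lie algebra in terms of the Weyl group. Shi \cite{Shi} recently showed that this description holds over every commutative ring if the center is replaced by the invariants of the group scheme. These invariants are only the degree-zero part of a cohomology ring. Unless the group is a torus, they exhaust the center only over torsion-free rings \cite[Cor.~1.2]{Shi}. We determine both the cohomology ring and the center, with no restriction on the group or the ring.

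Throughout, \(G\supset B\supset T\) are a split connected reductive group over \(\Z\), a Borel subgroup and a split maximal torus, and \(N\) is the unipotent radical of \(B\). Their Lie algebras are \(\fg,\fb,\fh,\fn\). We denote the Weyl group by \(W\), its longest element by \(w_0\), the simple roots by \(\alpha_i\), and the simple coroots by \(h_i\in\fh\). For a commutative ring \(R\), put \(U_R=U_R(\fg_R)\) and \(S_R=\Sym_R(\fh_R)\).

The dot action and its divided differences on \(S_\Z\) are given by
\[
s_i\bullet H=H-\alpha_i(H)(h_i+1)\quad(H\in\fh),\qquad
\partial_if=\frac{f-s_i\bullet f}{h_i+1}.
\]
The \(\partial_i\) generate the \emph{nil-Coxeter ring} \(\cN\), which is free of rank \(|W|\) over \(\Z\) and is augmented by \(\partial_i\mapsto0\). Together with \(S_\Z\), they generate the \emph{nil-Hecke ring} \(\cH_\Z\). Set \(\cH_R=\cH_\Z\otimes R\).

\begin{theorem}\label{thm:main}
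For every commutative ring \(R\), there is an isomorphism of graded \(R\)-algebras, natural in \(R\),
\[
\rH^*(G_R,U_R)\iso\Ext^*_{\cH_R}(S_R,S_R)=\Ext^*_{\cN}(\Z,S_R).
\]
In degree zero it is the Harish-Chandra projection \(U_R^{G_R}\iso S_R^{W,\bullet}\).
\end{theorem}

Theorem~\ref{thm:graded} refines this by computing the cohomology of each step of the PBW filtration. Its degree-zero case is \cite[Thm.~1.1]{Shi}, including strictness.

To describe the center, let \(\tD\) be the sheaf on \(G/B\) of \(T\)-invariant crystalline differential operators on \(G/N\). Let \(\tg=G\times^B\fn^\perp\) be the Grothendieck--Springer space over \(\fg^*\). Put
\[
\cA_R=\Gamma(G/B,\tD\otimes R),\qquad \cC_R=\cO(\tg_R).
\]
The algebra \(\cA_R\) contains \(U_R\) and a central copy of \(S_R\). For each prime \(p\), the \(p\)-curvature is a ring homomorphism \(\psi:\cC_{\F_p}\to\cA_{\F_p}\). It sends \(v\in\fg\) to \(v^p-v^{[p]}\), and \(H\in\fh\subset S_{\F_p}\) to \(H^p-H\). For \(q=p^n\) with \(n\ge1\), let \(\Gamma_q\subset\cA_\Z\) be the additive span of the powers \(z^{q/p}\), where \(z\in\cA_\Z\) reduces modulo \(p\) to an element of the image of \(\psi\). Sums over \(q\) always run through all prime powers \(q>1\).

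\begin{theorem}\label{thm:center}
There is a unique action of \(W\) on the ring \(\cA_\Z\) which fixes \(U_\Z\) and extends the dot action on \(S_\Z\). For every commutative ring \(R\), we have \(\cA_R=\cA_\Z\otimes R\), \(U_R=\cA_R^W\) and
\[
Z(U_R)=\Bigl(S_R+\sum_q\Ann_R(q)\,S_\Z\,\Gamma_q\Bigr)^W.
\]
For every prime \(p\), this gives
\[
Z(U_{\F_p})\simeq\bigl(\cC_{\F_p}\otimes_{S_{\F_p},\psi}S_{\F_p}\bigr)^W,
\]
where \(W\) acts on the first factor through the associated graded action and on the second by the dot action.
\end{theorem}

Away from a few primes, the answer can be written inside \(U_R\). Let \(m\) be the number of positive roots. Let \(t\) be the positive generator of the ideal \(\partial_{w_0}(\Sym^m\fh)\subset\Z\), where \(\partial_{w_0}\) is the product of the \(\partial_i\) along a reduced word for \(w_0\). This is the torsion index of the Langlands dual group. By Demazure \cite{Demazure}, a prime \(p\) divides \(t\) exactly when \(X^*(T)/\Z\Phi\) has \(p\)-torsion or the root system \(\Phi\) of \(G\) has a component in the following list:
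\begin{equation}\label{eq:primes}
\begin{array}{ll}
p=2:& C_n\ (n\ge3),\ D_n\ (n\ge4),\ E_6,\ E_7,\ E_8,\ F_4,\ G_2;\\
p=3:& E_6,\ E_7,\ E_8,\ F_4;\\
p=5:& E_8.
\end{array}
\end{equation}
For \(q=p^n\), let \(\Lambda_q\subset U_\Z\) be the subring generated by the powers \(e_\alpha^q\) of the root vectors and by the elements \((H^p-H)^{q/p}\), with \(H\) in a fixed basis of \(\fh\). The image of \(\Lambda_p\) in \(U_{\F_p}\) is the \(p\)-center \(Z_p\).

\begin{theorem}\label{thm:generation}\leavevmode
\begin{enumerate}
\item If \(\Ann_R(t)=0\), then
\[
Z(U_R)=R\,Z(U_\Z)+\sum_q\Ann_R(q)\,Z(U_\Z)\,\Lambda_q.
\]
\item If \(p\nmid t\), then \(Z(U_{\F_p})\simeq Z_p\otimes_{Z_p^G}U_{\F_p}^G\).
\item If \(p\) is odd and divides \(t\), then \(Z_p\) and \(U_{\F_p}^G\) do not generate \(Z(U_{\F_p})\).
\end{enumerate}
\end{theorem}

Part (3) fails for \(p=2\). For \(\mathrm{SL}_2\), we have \(t=2\), while the center is \(\F_2[e^2,f^2,h]\) and \(h\) is invariant. We do not classify the groups for which generation holds when \(p=2\) divides \(t\). Their centers are nevertheless given by Theorem~\ref{thm:center}.

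\subsection{Base change}

For \(\mathrm{SL}_2\), invariants do not commute with base change \cite[\S1.2]{Shi}. The higher cohomology accounts for this and leads to an exact criterion.

\begin{theorem}\label{thm:basechange}
Let \(R\) be a commutative ring.
\begin{enumerate}
\item The groups \(\rH^n(G_R,U_R)\), \(n>0\), are killed by \(t\). If \(t\) is not a unit in \(R\), then all of them are nonzero.
\item The map \(Z(U_\Z)\otimes R\to U_R^{G_R}\) is bijective if and only if \(\Ann_R(t)=0\).
\end{enumerate}
\end{theorem}

For example, for \(\mathrm{SL}_2\) we have \(\cN=\Z[\partial]/(\partial^2)\). With \(y=h+1\), the operator \(\partial\) kills even powers of \(y\) and sends \(y^{2j+1}\) to \(2y^{2j}\). Theorem~\ref{thm:main} gives \(\rH^n(\mathrm{SL}_2,U_\Z)\simeq\F_2[y^2]\) for all \(n>0\).

\subsection{Chevalley restriction}

Write \(S_R^0\) for \(S_R\) with the action of the unshifted operators \(\partial_i^0=h_i^{-1}(1-s_i)\), defined over \(\Z\) and then extended to \(R\).

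\begin{theorem}\label{thm:chevalley}
For every commutative ring \(R\),
\[
\rH^*(G_R,\Sym_R(\fg_R))\simeq\Ext^*_\cN(\Z,S_R^0).
\]
In particular, Chevalley restriction maps \(\Sym_R(\fg_R)^{G_R}\) isomorphically onto \(\bigcap_i\ker\partial_i^0\).
\end{theorem}

This identifies the image also in the cases where, by \cite[Thm.~1.3]{Shi}, it is smaller than \(S_R^W\).

\subsection{Earlier methods}

Shi's proof combines a parabolic intersection lemma with calculations in rank one and a central extension. We take from \cite{Shi} the induced modules attached to \(B\) and to the minimal parabolics, and the idea of recovering \(U_R\) from them. Our argument does not use Shi's isomorphism and treats all root data at once.

In characteristic \(p\), the description of the center by \(Z_p\) and the invariants is due to Veldkamp \cite{Veldkamp} for large \(p\). It was studied further by Kac and Weisfeiler \cite{KW}, and is known for very good \(p\) \cite{MR} and under Jantzen's standard hypotheses \cite[Thm.~3.5]{BG}. Braun \cite{Braun} proved it for \(\mathfrak{pgl}_n\) with \(p\mid n\), and showed that generation fails for \(\mathfrak{sl}_p\) with \(p\) odd.

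Over \(\Z/p^n\), Stewart and Vologodsky \cite{SV} computed the center of rings of differential operators by lifting \(p\)-th powers. We use this device. Tikaradze \cite{Tikaradze} extended their result to algebras whose center modulo \(p\) is normal and generically symplectic. Mamani-Velasco and Tikaradze \cite{MT} determined the center of \(U(\mathfrak{sl}_2)\) over \(\Z/p^n\) for odd \(p\). Theorem~\ref{thm:generation}(1) extends their generation statement to arbitrary rank.

The model for Theorem~\ref{thm:basechange}(1) is a theorem of Totaro \cite{Totaro}: over a field, \(\rH^{>0}(G,\Sym\fg^*)\) vanishes exactly when the characteristic is not a torsion prime of \(G\). The use of divided differences in place of \(W\) goes back to \cite{BGG,Demazure,KK}; see \cite{HS} for equivariant cohomology. The isomorphism \(\cA_k\simeq U_k\otimes_{U_k^G}S_k\) is known over fields of characteristic zero or of very good characteristic; see \cite[\S3.4]{BMR}. Our Koszul computation follows \cite[II.6.18 and II.12.12]{Jantzen}.

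\subsection{Strategy of proof}

We construct an action of \(\cN\) on \(\cA_\Z\), in which \(\partial_i\) is a connecting homomorphism for the fibration \(G/B\to G/Q_i\) over a minimal partial flag variety. The key result, which we call the \emph{freeness theorem}, is
\[
\cA_R\simeq\Hom_\Z(\cN,U_R)
\]
as modules over \(U_R\otimes\cN\). Thus \(U_R\) is the derived \(\cN\)-invariants of \(\cA_R\). A weight argument shows that \(S_R\) is the derived \(G\)-invariants of \(\cA_R\). Interchanging the two operations proves Theorem~\ref{thm:main}. For the center we take \(\fg\)-invariants instead, and these can be computed locally in a Weyl algebra.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the facts we need on divided differences and on line bundles. The freeness theorem is proved in Section~\ref{sec:free}. Section~\ref{sec:cohomology} deduces the results on cohomology, and Section~\ref{sec:center} treats the center.

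\section{Preliminaries}\label{sec:prelim}

\subsection{Root data and Rees algebras}

Put \(X=X^*(T)\) and identify \(\fh\) with \(X_*(T)\). The positive roots \(\Phi^+\) are the weights of \(\fn\), and \(\rho\) is half their sum. Root vectors are normalized so that \([e_\alpha,e_{-\alpha}]\) is the coroot \(h_\alpha\). We abbreviate \(e_{\alpha_i},e_{-\alpha_i}\) to \(e_i,f_i\). The minimal parabolic \(Q_i\supset B\) attached to \(\alpha_i\) has Lie algebra \(\fl_i\oplus\fu_i\), where \(\fl_i\) is the Levi factor. Thus \(\fn=\Z e_i\oplus\fu_i\).

Let \(\sU\) be the \(\Z[\hbar]\)-algebra generated by \(\fg\) with relations \(xy-yx=\hbar[x,y]\), and let \(\sS=\Sym(\fh)[\hbar]\). Both are graded, with \(\fg\), \(\fh\) and \(\hbar\) in degree one. For a commutative \(\Z[\hbar]\)-algebra \(K\), a subscript \(K\) denotes \(-\otimes_{\Z[\hbar]}K\). There are three cases of interest:
\begin{itemize}
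\item \(K=R\) and \(\hbar=1\), where \(\sU_K=U_R\);
\item \(K=R\) and \(\hbar=0\), where \(\sU_K=\Sym_R(\fg_R)\);
\item \(K=R[\hbar]\), where the degree-\(d\) part of \(\sU_K\) is the PBW step \(F_dU_R\).
\end{itemize}

\subsection{Divided differences}

Let \(W\) act on \(\sS\) over \(\Z[\hbar]\) by \(s_iH=H-\alpha_i(H)(h_i+\hbar)\), and put \(\partial_i=(h_i+\hbar)^{-1}(1-s_i)\). Then
\begin{equation}\label{eq:leibniz}
\partial_iH=\alpha_i(H),\qquad
\partial_i(fg)=\partial_i(f)g+s_i(f)\partial_i(g).
\end{equation}
Over \(\Q\), the substitution \(H\mapsto H+\hbar\rho(H)\) identifies these with the usual divided differences. We therefore have the following facts \cite{BGG,Demazure,KK}. The product \(\partial_w\) along a reduced word depends only on \(w\). One has \(\partial_v\partial_w=\partial_{vw}\) if the lengths add, and \(\partial_v\partial_w=0\) otherwise. The subring \(\cH\subset\End(\sS)\) generated by \(\sS\) and the \(\partial_i\) is free over \(\sS\) on the \(\partial_w\).

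Thus \(\cN=\bigoplus_w\Z\partial_w\), and \(\sS=\cH\otimes_\cN\Z\). The group \(W\) acts on any \(\cH\)-module \(M\) through
\begin{equation}\label{eq:reflection}
s_i=1-(h_i+\hbar)\partial_i.
\end{equation}
Write \(M^\cN=\bigcap_i\ker\partial_i\). For \(x\in M^\cN\), the map \(f\mapsto fx\) from \(\sS\) to \(M\) is \(\cH\)-linear. By \eqref{eq:leibniz}, \(\sS_K^\cN\) is central in \(\cH_K\).

\begin{lemma}\label{lem:generation}
Let \(M\) be an \(\cH_K\)-module, \(f\in\sS_K\), and \(a=\partial_{w_0}f\). Then \(a^{m+1}M\subset\sS_KM^\cN\). If \(a=1\), then \(\sS_K\) is free over \(\sS_K^\cN\), and \(\sS_K\otimes_{\sS_K^\cN}M^\cN\to M\) is bijective.
\end{lemma}
\begin{proof}
Put \(f_v=\partial_{v^{-1}w_0}f\). For \(\ell(u)\ge\ell(v)\), we have \(\partial_uf_v=\delta_{uv}a\). Suppose that \(x\in M\) is killed by every \(\partial_u\) with \(\ell(u)>d\). Then \(\partial_vx\in M^\cN\) for \(\ell(v)=d\), and
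\[
ax-\sum_{\ell(v)=d}f_v\,\partial_vx
\]
is killed by every \(\partial_u\) with \(\ell(u)\ge d\). Descending from \(d=m\) gives \(a^{m+1}M\subset\sum_vf_vM^\cN\). If \(a=1\), the \(f_v\) are independent: given a relation \(\sum f_vx_v=0\) with \(x_v\in M^\cN\), apply \(\partial_v\) for a longest \(v\) with \(x_v\ne0\). This holds in particular for \(M=\sS_K\), and the last assertion follows.
\end{proof}

\begin{lemma}\label{lem:torsion}
We have \(1\in\partial_{w_0}(\sS_K)\) if and only if \(t\) is a unit in \(K\).
\end{lemma}
\begin{proof}
The operator \(\partial_{w_0}\) has degree \(-m\), so it maps \(\Sym^m\fh\) into \(\Z\), independently of the value of \(\hbar\). Hence \(t\in\partial_{w_0}(\sS)\), which proves one implication. For the other, we may assume that \(K\) is a field of characteristic \(p\mid t\).

We first find a set \(I\) of simple roots such that \(p\) divides the index \(t_I\) of the corresponding Levi subgroup, and such that its half-sum of positive roots \(\rho_I\) lies in \(X\otimes\Z_{(p)}\). For odd \(p\), take all simple roots. Let \(p=2\). If \(\Phi\) has a component listed in \eqref{eq:primes}, take a subdiagram of type \(C_3\), \(D_4\) or \(G_2\). In these types \(\rho_I\) belongs to the root lattice. Otherwise \(X/\Z\Phi\) has \(2\)-torsion, so \(\sum_{i\in I}\alpha_i\in2X\) for some nonempty \(I\). A connected subdiagram with at least two nodes has an end node \(i\) whose neighbor \(j\) has \(\alpha_j(h_i)\) odd. Pairing the sum with \(h_i\) shows that \(I\) has no such component. Thus \(\rho_I=\frac12\sum_{i\in I}\alpha_i\in X\), and \(X/\Z I\) has \(2\)-torsion, as required.

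By \eqref{eq:leibniz}, the automorphism \(\tau:H\mapsto H+\hbar\rho_I(H)\) of \(\sS_K\) satisfies \(\partial_i\tau=\tau\partial_i^0\) for \(i\in I\). Let \(w_I\) be the longest element for \(I\). Since \(\partial_{w_0}=\partial_{w_I}\partial_{w_Iw_0}\), the assumption \(1\in\partial_{w_0}(\sS_K)\) would give \(1\in\partial^0_{w_I}(S_K)\). As \(\partial^0_{w_I}\) is homogeneous, this contradicts \(p\mid t_I\).
\end{proof}

\subsection{Induction and exterior powers}

For a \(B\)-module \(M\), write \(\Ind^jM=R^j\Ind_B^GM\). This is the cohomology of the associated sheaf on \(G/B\). We use the following standard facts \cite[I.4, I.5 and II.8]{Jantzen}:
\begin{itemize}
\item derived induction is transitive, and \(\rH^*(G,R\Ind_B^GM)=\rH^*(B,M)\);
\item \(R\Ind_B^G(V\otimes M)=V\otimes R\Ind_B^GM\) for a flat \(G\)-module \(V\), and likewise for \(Q_i\) in place of \(G\);
\item \(R\Ind_B^G\Z=\Z\) and \(R\Ind_B^{Q_i}\Z=\Z\).
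\end{itemize}
In particular, \(R\Ind_B^GV=R\Ind_{Q_i}^GV\) for a flat \(Q_i\)-module \(V\). The cohomology of a \(G_K\)-module may be computed over \(G\) or over \(G_K\), since the Hochschild complexes coincide.

Put \(\Phi_w=\Phi^+\cap w\Phi^-\). This set has \(\ell(w)\) elements, and their sum is \(\rho-w\rho\).

\begin{lemma}\label{lem:bott}
Let \(\mu\) be the sum of a subset \(\Psi\subset\Phi^+\). If \(\Psi=\Phi_w\), then \(R\Ind_B^G\Z_\mu=\Z[-\ell(w)]\). If \(\Psi\) is not of this form, then \(R\Ind_B^G\Z_\mu=0\).
\end{lemma}
\begin{proof}
Fix a \(W\)-invariant Euclidean norm, and put \(D(\nu)=R\Ind_B^G\Z_{\rho-\nu}\) for \(\nu\in\rho+\Z\Phi\). A character \(\lambda\) defines a line bundle of degree \(-\lambda(h_i)\) on \(Q_i/B\simeq\mathbb P^1_\Z\). Hence \(D(\nu)=0\) if \(\nu(h_i)=0\).

Suppose that \(a=\nu(h_i)>0\). The line bundle of \(\rho-s_i\nu\) on \(Q_i/B\) has only first cohomology. This is a free \(\Z\)-module with weights \(\rho-\nu+j\alpha_i\), \(0\le j<a\), each occurring once. Filtering it by weights shows that \(D(s_i\nu)[1]\) is an iterated extension of the \(D(\nu-j\alpha_i)\). For \(0<j<a\), the vector \(\nu-j\alpha_i\) is shorter than \(\nu\). So if \(D\) vanishes on all shorter vectors, then \(D(s_i\nu)=D(\nu)[-1]\).

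A dominant \(\nu\) with \(|\nu|<|\rho|\) vanishes on some \(h_i\). Induction on \(|\nu|\) now gives \(D(\nu)=0\) whenever \(|\nu|<|\rho|\), and then \(D(w\rho)=\Z[-\ell(w)]\).

Finally, \(\nu=\rho-\mu\) is half a signed sum of the positive roots, and \(W\) permutes the choices of signs. Choose \(w\) such that \(w^{-1}\nu=\rho-\sum_{\beta\in\Psi'}\beta\) is dominant. Then
\[
|\rho|^2-|\nu|^2=\Bigl(\rho+w^{-1}\nu,\ \sum_{\beta\in\Psi'}\beta\Bigr).
\]
This is positive unless \(\Psi'\) is empty, in which case \(\Psi=\Phi_w\).
\end{proof}

\begin{lemma}\label{lem:exterior}
Let \(\fa\) be \(\fn\) or \(\fu_i\), and put \(E_j(\fa)=\Ind^j(\bigwedge^j\fa)\).
\begin{enumerate}
\item \(\Ind^n(\bigwedge^j\fa)=0\) for \(n\ne j\). The module \(E_j(\fa)\) is finite free with trivial \(G\)-action, and \(E_j(\fn)\) has rank \(\#\{w:\ell(w)=j\}\).
\item For every field \(k\) and \(j>0\), the images of the \(E_j(\fu_i)\otimes k\) in \(E_j(\fn)\otimes k\) have zero intersection.
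\end{enumerate}
\end{lemma}
\begin{proof}
Refine the dominance order to a total order, and filter \(\bigwedge^j\fa\) by weights. By Lemma~\ref{lem:bott}, each quotient has cohomology only in degree \(j\). So \(E_j(\fa)\) acquires a filtration with one quotient \(\Z\) for each \(w\) of length \(j\) such that \(\Phi_w\) consists of roots of \(\fa\). The \(G\)-action is trivial because it is trivial over \(\Q\). This proves (1).

The map \(E_j(\fu_i)\to E_j(\fn)\) is filtered. On the quotient indexed by \(w\), it is an isomorphism if \(\alpha_i\notin\Phi_w\), and its source is zero otherwise. The same holds over \(k\). Thus the leading term of a nonzero element of the image is indexed by some \(w\) with \(\alpha_i\notin\Phi_w\). For \(w\ne1\), the set \(\Phi_w\) contains a simple root, which proves (2).
\end{proof}

\section{The freeness theorem}\label{sec:free}

\subsection{The induced modules}

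Give \(\sV=\sU/\sU\fn\) and \(\sV_i=\sU/\sU\fu_i\) the adjoint actions of \(B\) and \(Q_i\), respectively. Define
\[
\sA=\Ind_B^G\sV,\qquad \sA_i=\Ind_B^G\sV_i.
\]
These are graded \(G\)-equivariant left \(\sU\)-modules. Right multiplication by \(\sS\) on \(\sV\) commutes with \(B\) and \(\sU\), so \(\sS\) acts on \(\sA\) as well. For a graded \(\sU\)-module \(M\), put \(\overline M=M/\sU_{>0}M\).

\begin{proposition}\label{prop:koszul}
We have \(\Ind^n\sV=0\) for \(n>0\). The module \(\sA\) has a filtration by graded equivariant submodules
\[
\sU=\sA^{\le0}\subset\sA^{\le1}\subset\dots\subset\sA^{\le m}=\sA,\qquad
\sA^{\le j}/\sA^{\le j-1}\simeq\sU\otimes E_j(\fn),
\]
with \(E_j(\fn)\) in degree \(j\). Thus \(\sA\) is graded free of rank \(|W|\) over \(\sU\), and \(\overline\sA=\bigoplus_jE_j(\fn)\). The analogous statements hold for \(\sV_i\) and \(\sA_i\), with \(E_j(\fu_i)\) in place of \(E_j(\fn)\), compatibly with the map \(\sA_i\to\sA\).
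\end{proposition}
\begin{proof}
For \(\fa=\fn\) or \(\fu_i\), the Chevalley--Eilenberg complex \(\sU\otimes\bigwedge^\bullet\fa\) is graded, \(B\)-equivariant and \(\sU\)-linear. It resolves \(\sU/\sU\fa\), because modulo \(\hbar\) it is the Koszul complex of a direct summand of \(\fg\). The first page of its hypercohomology spectral sequence consists of the modules \(\sU\otimes\Ind^n(\bigwedge^j\fa)\), in total degree \(n-j\). By Lemma~\ref{lem:exterior}(1), it is concentrated in total degree zero. All the assertions follow, the last one by functoriality in \(\fa\).
\end{proof}

\begin{lemma}\label{lem:acyclic}
For every \(K\), we have \(R\Ind_B^G\sV_K=\sA_K\). Moreover, \(\sA_K^G=\sS_K\) and \(\rH^n(G,\sA_K)=0\) for \(n>0\).
\end{lemma}
\begin{proof}
The \v Cech complex computing \(R\Ind_B^G\sV\) is a bounded complex of flat \(\Z[\hbar]\)-modules. Its only cohomology is the free module \(\sA\), in degree zero. Tensoring with \(K\) proves the first assertion.

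Hence \(\rH^*(G,\sA_K)=\rH^*(B,\sV_K)\), which is computed by the weight-zero part of the Hochschild complex \(\sV_K\otimes\cO(N)^{\otimes\bullet}\). All weights of \(\sV\) and of \(\cO(N)\) are sums of negative roots, and their weight-zero parts are \(\sS\) and \(\Z\). We are left with the Hochschild complex of the trivial group with coefficients in \(\sS_K\).
\end{proof}

\subsection{Divided differences on the induced module}

By PBW, right multiplication by \(e_i\) gives an exact sequence of \(B\)-equivariant \(\sU\)-modules
\begin{equation}\label{eq:basic}
0\longrightarrow\sV_i\otimes\Z_{\alpha_i}\longrightarrow\sV_i\longrightarrow\sV\longrightarrow0,
\end{equation}
where \(\Z_{\alpha_i}=\Z e_i\) has degree one. Since \(R\Ind_B^{Q_i}\Z_{\alpha_i}\simeq\Z[-1]\), the tensor identity for \(Q_i\) gives \(R\Ind_B^G(\sV_i\otimes\Z_{\alpha_i})\simeq\sA_i[-1]\). The long exact sequence of \eqref{eq:basic} therefore reduces to
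\begin{equation}\label{eq:split}
0\longrightarrow\sA_i\xrightarrow{\ r_i\ }\sA\xrightarrow{\ \delta_i\ }\sA_i\longrightarrow0.
\end{equation}
The map \(\delta_i\) has degree \(-1\) and is canonical up to a sign, which we fix in the next proof. Since \(\sA_i\) is free, \eqref{eq:split} splits over \(\sU\).

\begin{proposition}\label{prop:action}
The action of \(\sS\) on \(\sA\) extends to an action of \(\cH\) in which \(\partial_i\) acts as \(r_i\delta_i\). This action commutes with \(G\) and \(\sU\), and it is the standard one on \(\sA^G=\sS\). Moreover, \(\sA\otimes\Q\) is generated by \(\sS\) over \(\sU\otimes\Q\).
\end{proposition}
\begin{proof}
We first compute \(r_i\delta_i\) on \(\sS\). It kills \(1\) and \(\hbar\), because it has degree \(-1\) and is \(\Z[\hbar]\)-linear. On invariants of degree one, \(\delta_i\) is the connecting map of \eqref{eq:basic} with values in
\[
\rH^1(B,\Z_{\alpha_i})=(\Ind^1\Z_{\alpha_i})^G\simeq\Z.
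\]
This group consists of the homomorphisms \(N\to\mathbb G_a\) on which \(T\) acts through the appropriate character. It is generated by the coordinate \(\gamma_i\) along the root subgroup of \(\alpha_i\). For \(n\in N\), we have \(\Ad(n)H\equiv H-\alpha_i(H)\gamma_i(n)e_i\) modulo \(\fu_i\). We can therefore choose the sign so that \(r_i\delta_i(H)=\alpha_i(H)\).

Let \(z\) be an element of \(\ker\alpha_i\subset\fh\), or the Casimir element \((h_i+\hbar)^2+4f_ie_i\). It is invariant under the Levi subgroup of \(Q_i\). Hence right multiplication by \(z\) is a \(Q_i\)-equivariant endomorphism of \(\sV_i\) which commutes with right multiplication by \(e_i\). On \(\sV=\sV_i/\sV_ie_i\), the Casimir element acts as \((h_i+\hbar)^2\). It follows that \(r_i\delta_i\) commutes with \(\ker\alpha_i\) and with \((h_i+\hbar)^2\). Over \(\Q\), these elements and \(\hbar\) generate the \(s_i\)-invariants of \(\sS\), over which \(1,h_i+\hbar\) is a basis. As \(r_i\delta_i\) and \(\partial_i\) agree on this basis, they agree on \(\sS\).

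By complete reducibility over \(\Q\), the invariants of \(\sA\otimes\Q\) map onto the trivial module \(\overline\sA\otimes\Q\). The graded Nakayama lemma gives the last assertion of the proposition. Since \(\sA\) is torsion-free, a \(\sU\)-linear endomorphism of \(\sA\) which vanishes on \(\sS\) is therefore zero. So every relation among the generators of \(\cH\subset\End(\sS)\) holds on \(\sA\).
\end{proof}

\subsection{Proof of the theorem}

Let \(\cN\) act on \(\Hom_\Z(\cN,\sU)\) by \((x\phi)(y)=\phi(yx)\).

\begin{theorem}[The freeness theorem]\label{thm:free}
There is an isomorphism of \(\sU\otimes\cN\)-modules \(\sA\simeq\Hom_\Z(\cN,\sU)\). For every \(K\), the following hold.
\begin{enumerate}
\item \(\sA_K^\cN=\sU_K\), and \(\Ext^n_\cN(\Z,\sA_K)=0\) for \(n>0\).
\item The map \(\partial_{w_0}:\sA_K\to\sU_K\) is surjective, with kernel \(\sA_K^{\le m-1}\).
\end{enumerate}
\end{theorem}
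\begin{proof}
Choose a graded \(\sU\)-linear retraction \(\epsilon:\sA\to\sU\); it need not be \(G\)-equivariant. Define
\[
\Theta:\sA\longrightarrow\Hom_\Z(\cN,\sU),\qquad\Theta(a)(y)=\epsilon(ya).
\]
This map is \(\sU\otimes\cN\)-linear. Both sides are graded free of rank \(|W|\) over \(\sU\), where the element dual to \(\partial_w\) has degree \(\ell(w)\). By the graded Nakayama lemma, it suffices to prove that \(\overline\Theta\otimes k\) is injective for every field \(k\).

The sequence \eqref{eq:split} is split, so the kernel of \(\partial_i\) on \(\overline\sA\otimes k\) is the image of \(\overline\sA_i\otimes k\). Lemma~\ref{lem:exterior}(2) then gives
\[
(\overline\sA\otimes k)^\cN=k\cdot1.
\]
The augmentation ideal of \(\cN\) is nilpotent, so every nonzero submodule of \(\overline\sA\otimes k\) contains \(1\). Since \(\overline\Theta(1)\ne0\), the kernel of \(\overline\Theta\otimes k\) is zero. Thus \(\Theta\) is an isomorphism.

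Now \(\sA_K\simeq\Hom_\Z(\cN,\sU_K)\) is coinduced from \(\Z\). This gives (1) and the surjectivity in (2). The operator \(\partial_{w_0}\) kills \(\sA^{\le m-1}\), which is generated in degrees less than \(m\). It induces a surjection from the free rank-one module \(\sA/\sA^{\le m-1}\) onto \(\sU\), and this must be an isomorphism. Base change completes the proof.
\end{proof}

Since \(\ker\partial_i=\sA_{i,K}\), part (1) contains the parabolic intersection lemma \cite[Thm.~3.6]{Shi}, without its assumption on the coroots.

\section{Harish-Chandra isomorphism in all degrees}\label{sec:cohomology}

\subsection{The cohomology ring}

\begin{theorem}\label{thm:graded}
For every commutative \(\Z[\hbar]\)-algebra \(K\), there is a natural isomorphism of graded \(K\)-algebras
\[
\rH^*(G_K,\sU_K)\iso\Ext^*_{\cH_K}(\sS_K,\sS_K)=\Ext^*_\cN(\Z,\sS_K).
\]
In degree zero it is reduction modulo \(\sU_K\fn\). For \(K=R[\hbar]\), it identifies \(\rH^n(G_R,F_dU_R)\) with the degree-\(d\) part of \(\Ext^n_\cN(\Z,\sS_K)\).
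\end{theorem}
\begin{proof}
Choose a resolution \(L_\bullet\to\Z\) by finitely generated graded free \(\cN\)-modules. It splits over \(\Z\), so \(L'=\cH_K\otimes_\cN L=\sS_K\otimes_\Z L\) is a free resolution of \(\sS_K\) over \(\cH_K\). This identifies the two Ext groups. Consider the complex of equivariant \(\sU_K\)-modules
\[
I=\Hom_\cN(L,\sA_K)=\Hom_{\cH_K}(L',\sA_K).
\]
By Theorem~\ref{thm:free}(1), it resolves \(\sU_K\). By Lemma~\ref{lem:acyclic}, its terms are \(G\)-acyclic and \(I^G=\Hom_\cN(L,\sS_K)\). This gives the isomorphism \(\phi\) of the theorem, its naturality, its description in degree zero, and its compatibility with the grading.

For multiplicativity, note that \(I\) is also a right module over the differential graded algebra \(\End_{\cH_K}(L')\), and that this action commutes with \(G\) and \(\sU_K\). Hence \(\rH^*(G,I)\) is a bimodule, with \(\rH^*(G_K,\sU_K)\) acting on the left and \(\Ext^*_{\cH_K}(\sS_K,\sS_K)\) on the right. On each side it is free of rank one on the class \(\iota\) of the map \(L'\to\sS_K\subset\sA_K\). The isomorphism \(\phi\) is characterized by \(x\iota=\iota\phi(x)\). Therefore \(\iota\phi(xy)=x\iota\phi(y)=\iota\phi(x)\phi(y)\).
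\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:chevalley}]
Take \(K=R\), with \(\hbar=1\) and \(\hbar=0\), respectively. On elements of weight zero, reduction modulo \(\sU_K\fn\) is Harish-Chandra projection in the first case and Chevalley restriction in the second. The polynomial \(h_i+1\) has constant term \(1\), so it is a nonzerodivisor in \(S_R\). By \eqref{eq:reflection}, it follows that \(S_R^\cN=S_R^{W,\bullet}\).
\end{proof}

\subsection{Torsion primes}

\begin{proposition}\label{prop:vanishing}
For every \(K\) and every \(n>0\), the group \(\rH^n(G,\sU_K)\) is killed by \(t\). It is zero if and only if \(t\) is a unit in \(K\).
\end{proposition}
\begin{proof}
Choose \(f\in\sS\) with \(\partial_{w_0}f=t\). Multiplication by \(t\) on \(\sU_K\) is the composite of the equivariant maps \(u\mapsto uf\) and \(\partial_{w_0}\). It thus factors through the acyclic module \(\sA_K\).

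Conversely, suppose that \(\rH^n(G,\sU_K)=0\). In the exact sequence
\[
0\longrightarrow\sA_K^{\le m-1}\longrightarrow\sA_K\xrightarrow{\ \partial_{w_0}\ }\sU_K\longrightarrow0,
\]
the first term is an iterated extension of copies of \(\sU_K\), so its \(n\)-th cohomology vanishes. If \(n\ge2\), acyclicity of \(\sA_K\) gives \(\rH^{n-1}(G,\sU_K)=0\). We may therefore assume that \(n=1\). Then \(\partial_{w_0}:\sS_K\to\sU_K^G\) is surjective, and Lemma~\ref{lem:torsion} shows that \(t\) is a unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basechange}]
Part (1) is a case of Proposition~\ref{prop:vanishing}. For (2), note that \(Z(U_\Z)=U_\Z^G\), as can be checked over \(\Q\). The Hochschild complex of \(U_\Z\) is \(\Z\)-flat, so there is an exact sequence
\[
0\longrightarrow Z(U_\Z)\otimes R\longrightarrow U_R^{G_R}\longrightarrow\Tor_1^\Z(\rH^1(G,U_\Z),R)\longrightarrow0.
\]
The functor \(\Tor_1^\Z\) is left exact in each variable. If \(\Ann_R(t)=0\), then \(t\) acts on the last term both injectively and as zero, so this term vanishes. Otherwise \(\Ann_R(p)\ne0\) for some prime \(p\mid t\). Part (1), applied to \(\Z_{(p)}\), shows that \(\rH^1(G,U_\Z)\) contains \(\Z/p\). The last term then contains \(\Ann_R(p)\).
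\end{proof}

\section{The center over arbitrary rings}\label{sec:center}

\subsection{Differential operators}

Let \(\pi:G/N\to G/B\) be the natural \(T\)-torsor. Then \(\tD=(\pi_*\mathcal D_{G/N})^T\), where \(\mathcal D\) denotes differential operators without divided powers. The associated graded sheaf of \(\tD\) is the direct image of \(\cO_{\tg}\). The left action of \(G\) gives a homomorphism \(U_\Z\to\cA_\Z\), and the commutator with \(v\in\fg\) is the derivative of the \(G\)-action on \(\tD\).

We compare \(\tD\) with the modules of Section~\ref{sec:free}. As a right \(\cO\)-module, \(\tD\) is the equivariant sheaf associated with its fiber \(M\) at the base point. This fiber is a left \(U_\Z\)-module with \(\gr M=\Sym(\fg/\fn)\). No positive root is a weight of \(M\), so \(\fn\) kills the class of \(1\). The resulting map \(U_\Z/U_\Z\fn\to M\) is an isomorphism, since it is one on associated graded modules. Hence \(\sA\) is the Rees algebra of \(\cA_\Z\). By Lemma~\ref{lem:acyclic},
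\[
\cA_R=\sA/(\hbar-1)\otimes R,\qquad \cC_R=\sA/\hbar\otimes R=\gr\cA_R.
\]
The right action of \(T\) on \(G/N\) gives a central subalgebra of \(\cA_\Z^G\). Comparing symbols shows that it is all of \(\cA_\Z^G=S_\Z\). Multiplication by an element of this subalgebra is the action used in Section~\ref{sec:free}, since both are \(U_\Z\)-linear on \(M\) and agree on the class of \(1\).

The group \(W\) acts on \(\sA\) by \eqref{eq:reflection}, and \(w(uf)=u\,w(f)\) for \(u\in\sU\) and \(f\in\sS\). Such products span \(\sA\otimes\Q\), and \(\sS\) is central. So \(W\) acts by ring automorphisms, and the action on \(\cA_\Z\) is the only one with the properties required in Theorem~\ref{thm:center}. Multiplication by \(h_i+1\) is injective on \(U_R/U_R\fn_R\), which is free over \(S_R\). It is therefore injective on \(\cA_R\), and Theorem~\ref{thm:free} gives
\begin{equation}\label{eq:Winv}
\cA_R^W=\cA_R^\cN=U_R.
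\end{equation}

The Weyl translates of the big cell cover \(G/B\). We call them \emph{charts}. Each is an affine space over which \(\pi\) is trivial, so the sections of \(\tD\) over it form the algebra \(\cW\otimes S_\Z\). Here \(\cW\) is the Weyl algebra on \(x_1,\dots,x_m\) and \(y_j=\partial/\partial x_j\). Commutators with these generators act on the ordered monomials \(x^ay^b\) as partial derivatives, up to sign. Consequently
\begin{equation}\label{eq:weyl}
Z(\cW\otimes S_R)=\bigoplus_{a,b}\Ann_R(\gcd(a,b))\,x^ay^b\otimes S_\Z,
\end{equation}
where the gcd is taken over all \(2m\) exponents.

\subsection{The centralizer of the Lie algebra}

\begin{lemma}\label{lem:orbit}
For every algebraically closed field \(k\), there is \(\xi\in\fn_k^\perp\) with \(\fb_k\cdot\xi=\fb_k^\perp\).
\end{lemma}
\begin{proof}
Let \(\Psi\) be the set of positive roots whose coroots vanish in \(\fh_k\). Since \(\alpha(h_\alpha)=2\), it is empty unless \(k\) has characteristic \(2\), and \(h_\alpha/2\in\fh\) for \(\alpha\in\Psi\). For distinct \(\alpha,\gamma\in\Psi\), the integers \(\alpha(h_\gamma)\) and \(\gamma(h_\alpha)\) are even and their product lies between \(0\) and \(3\). Thus \(\gamma(h_\alpha/2)=\delta_{\alpha\gamma}\) for all \(\alpha,\gamma\in\Psi\).

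Choose \(\xi\) with \(\xi(h_\beta)\ne0\) for all positive \(\beta\notin\Psi\), with \(\xi(e_{-\alpha})=1\) for \(\alpha\in\Psi\), and with \(\xi=0\) on the other root vectors. Put \(v_\beta=h_\beta/2\) for \(\beta\in\Psi\), and \(v_\beta=e_\beta\) for the remaining positive roots. The matrix \(\xi([v_\beta,e_{-\gamma}])\), indexed by \(\beta,\gamma\in\Phi^+\), has nonzero diagonal entries. An off-diagonal entry is nonzero only if \(\gamma-\beta\in\Psi\). The matrix is thus triangular with respect to height, so the \(v_\beta\cdot\xi\) span \(\fb_k^\perp\).
\end{proof}

\begin{proposition}\label{prop:centralizer}
A section of \(\tD\otimes R\) over a chart which commutes with \(\fg\) is central.
\end{proposition}
\begin{proof}
By translation, we may work on the big cell. The algebra \(P=\gr(\cW\otimes S_\Z)\) is a polynomial ring over \(S_\Z\) in \(2m\) variables \(z_j\). The \(G\)-action on \(\tg\) preserves the fibers of \(\tg\to\fh^*\), so a basis of \(\fg\) acts on \(P\) by derivations \(\sum_jM_{ij}\,\partial/\partial z_j\).

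Take \(\xi\) as in Lemma~\ref{lem:orbit}. At the point \([1,\xi]\), the Lie algebra \(\fg_k\) maps onto the tangent space of the fiber, which is an extension of \(\fg_k/\fb_k\) by \(\fb_k^\perp\). Hence the matrix \(M\) has rank \(2m\) in every characteristic. The map \(M:P^{2m}\to P^{\dim\fg}\) is therefore injective, and remains so modulo every prime. Its cokernel is torsion-free, so \(M\otimes R\) is injective.

Now let a section commute with \(\fg\). Its symbol is killed by \(\fg\), and hence by all the \(\partial/\partial z_j\). Writing this symbol in ordered monomials gives a central element with the same symbol. Subtract it and use induction on the order.
\end{proof}

Let \(\cZ_R\) be the centralizer of \(\fg\) in \(\cA_R\). It is an \(\cH_R\)-submodule, since \(\cH\) commutes with \(G\). By Proposition~\ref{prop:centralizer}, it is the center of \(\cA_R\). From \eqref{eq:Winv} we obtain
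\begin{equation}\label{eq:centerinv}
Z(U_R)=\cZ_R^\cN=\cZ_R^W.
\end{equation}

\subsection{The \texorpdfstring{\(p\)}{p}-curvature}

In this subsection \(k=\F_p\), and we omit it from \(S\), \(\cC\) and \(\cZ\). The \(p\)-curvature \cite[\S\S1.3 and 2.3]{BMR} is a homomorphism of sheaves of rings on \(G/B\),
\[
\psi:\cO_{\tg_k}\longrightarrow Z(\tD\otimes k).
\]
It sends a function \(f\) on \(G/B\) to \(f^p\), and a \(T\)-invariant vector field \(\theta\) on \(G/N\) to \(\theta^p-\theta^{[p]}\). On a chart it sends the coordinates to \(x_j^p\), \(y_j^p\) and \(H^p-H\). If \(c\) is homogeneous, then \(\psi(c)\) has symbol \(c^p\). On \(\Sym(\fg_k)\), the map \(\psi\) is the usual isomorphism onto \(Z_p\). For \(q=p^n\), put \(\psi_q(c)=\psi(c)^{q/p}\).

\begin{lemma}\label{lem:reduction}
The elements of \(\Gamma_q\) are central modulo \(q\). The map \(\cC\otimes_{S,\psi_q}S\to\cA_k\) is injective, and its image is the reduction of \(\cZ_{\Z/q}\) modulo \(p\). In particular, \(\cZ=\cC\otimes_{S,\psi}S\).
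\end{lemma}
\begin{proof}
Suppose that \(z\in\cA_\Z\) is central modulo \(p^j\), with \(j\ge1\), and write \([z,a]=p^jb\). Then
\[
[z^p,a]=p^j\sum_{i=0}^{p-1}z^ibz^{p-1-i}\equiv p^{j+1}z^{p-1}b\equiv0\pmod{p^{j+1}}.
\]
This proves the first assertion, and shows that the image in question consists of reductions of elements of \(\cZ_{\Z/q}\).

The sheaf homomorphism \(\cO_{\tg_k}\otimes_{S,\psi_q}S\to\tD\otimes k\) is injective, with image \(k[x_j^q,y_j^q]\otimes S\) on each chart. By Proposition~\ref{prop:centralizer} and \eqref{eq:weyl}, the reduction of any element of \(\cZ_{\Z/q}\) lies in this subsheaf. Since \(S\) is finite free over \(\psi_q(S)\), the global sections of the subsheaf are \(\cC\otimes_{S,\psi_q}S\).
\end{proof}

\begin{lemma}\label{lem:equivariance}
The map \(\psi:\cC\to\cZ\) is \(W\)-equivariant.
\end{lemma}
\begin{proof}
Since \(h_i\) is a nonzerodivisor in \(\cC_\Z\), we have \(\cC_\Z^W=\cC_\Z^\cN=\Sym(\fg)\). Let \(c\in\cC\) be homogeneous. Lifting it to \(\cC_\Z\) shows that the polynomial \(\prod_w(x-wc)\) has coefficients in \(\Sym(\fg_k)\). Hence \(\prod_w(x-\psi(wc))\) has coefficients in \(U_k\), and these are fixed by \(W\).

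The commutative ring \(\cZ\) is a domain, because \(\gr\cA_k=\cC\) is one. So for each \(v\in W\), there is \(w\in W\) with \(v\psi(c)=\psi(wc)\). Taking symbols gives \((vc)^p=(wc)^p\), whence \(vc=wc\).
\end{proof}

\subsection{Completion of the description of the center}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
For an integer \(d\ge0\), put
\[
\cA^{[d]}=\{a\in\cA_\Z:[\fg,a]\subset d\cA_\Z\}.
\]
Then \(\cA^{[0]}=S_\Z\), since invariants of \(\fg\) and of \(G\) agree over \(\Q\). Put the commutator map \(F_j\cA_\Z\to\Hom(\fg,F_j\cA_\Z)\) in Smith normal form. After tensoring with \(R\), its kernel is a sum of modules \(\Ann_R(d)\,a\) with \(a\in\cA^{[d]}\). For \(d>0\), the ideal \(\Ann_R(d)\) is the sum of the \(\Ann_R(q)\) over the prime powers \(q\mid d\). Hence
\begin{equation}\label{eq:smith}
\cZ_R=S_R+\sum_q\Ann_R(q)\,\cA^{[q]}.
\end{equation}
For \(q=p^n\), Lemma~\ref{lem:reduction} gives
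\[
\cA^{[q]}=S_\Z\Gamma_q+p\,\cA^{[q/p]}.
\]
We have \(p\Ann_R(q)\subset\Ann_R(q/p)\) and \(\Ann_R(1)=0\). Induction on \(n\) therefore lets us replace \(\cA^{[q]}\) by \(S_\Z\Gamma_q\) in \eqref{eq:smith}. The first formula now follows from \eqref{eq:centerinv}. The second follows from Lemmas~\ref{lem:reduction} and~\ref{lem:equivariance}.
\end{proof}

\subsection{Generators of the center}

\begin{proof}[Proof of Theorem~\ref{thm:generation}(1) and (2)]
Let \(p\nmid t\) and \(k=\F_p\). Lemmas~\ref{lem:generation} and~\ref{lem:torsion}, applied to \(\cC_k\) with \(\hbar=0\), give
\begin{equation}\label{eq:tensor}
\cC_k=\Sym(\fg_k)\otimes_{\Sym(\fg_k)^G}S_k.
\end{equation}
Choose \(f\in S_\Z\) such that \(\partial_{w_0}f\) is an integer congruent to \(1\) modulo \(p\), and put \(\mathcal R(a)=\partial_{w_0}(af)\). The map \(\mathcal R:\cA_\Z\to U_\Z\) is \(U_\Z\)-linear. It sends \(S_\Z\) into \(Z(U_\Z)\), and modulo \(p\) it is the identity on \(U_\Z\).

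Let \(q=p^n\), and define \(U^{[q]}\) in the same way as \(\cA^{[q]}\). It is a subring of \(U_\Z\) containing \(\Lambda_q\), and the reduction of \(\Lambda_q\) is \(\psi_q(\Sym\fg_k)\). By Lemma~\ref{lem:reduction} and \eqref{eq:tensor}, any \(u\in U^{[q]}\) is congruent modulo \(p\) to a sum \(\sum\lambda_js_j\) with \(\lambda_j\in\Lambda_q\) and \(s_j\in S_\Z\). Applying \(\mathcal R\) gives \(u\equiv\sum\lambda_j\mathcal R(s_j)\). Thus
\[
U^{[q]}=Z(U_\Z)\Lambda_q+p\,U^{[q/p]}.
\]
The argument for \eqref{eq:smith} also gives \(Z(U_R)=R\,Z(U_\Z)+\sum_q\Ann_R(q)U^{[q]}\). If \(\Ann_R(t)=0\), only powers of primes \(p\nmid t\) contribute, and (1) follows by induction as before.

For (2), Lemma~\ref{lem:reduction} and \eqref{eq:tensor} give \(\cZ_k=Z_p\otimes_{Z_p^G}S_k\). On the other hand, Lemma~\ref{lem:generation} gives \(\cZ_k=Z(U_k)\otimes_{U_k^G}S_k\), with \(S_k\) free over \(U_k^G=S_k^\cN\). So the map \(Z_p\otimes_{Z_p^G}U_k^G\to Z(U_k)\) becomes bijective after a faithfully flat extension, and is itself bijective.
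\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generation}(3)]
We work over \(k=\F_p\), with \(p\) odd, and omit it from the notation. Assume that \(Z(U)=Z_p\,U^G\). We must show that \(p\nmid t\).

Put \(\cC'=\Sym(\fg)S\subset\cC\) and \(E=\cC/\cC'\). Let \(J\) be the radical of \(\Ann_S(E)\), and let \(\Delta\subset S\) be the ideal generated by \(\partial^0_{w_0}(S)\). Both ideals are homogeneous, and \(\Ann_S(E)\) is stable under the linear action of \(W\).

\smallskip
\noindent\emph{Step 1: \(J\subset\sqrt\Delta\).}
Let \(b\in\Ann_S(E)\) be \(W\)-invariant. The coroots are nonzero modulo \(p\), so \(b\) is killed by every \(\partial_i^0\). By Theorem~\ref{thm:free}(2), there is \(c\in\cC\) with \(\partial^0_{w_0}c=1\). Then
\[
b=\partial^0_{w_0}(bc)\in\partial^0_{w_0}(\cC')=\Sym(\fg)\,\partial^0_{w_0}(S).
\]
Restricting to the points \([1,\lambda]\in\tg\) with \(\lambda\in\fh^*\) gives \(b\in\Delta\). An arbitrary \(b\in\Ann_S(E)\) is a root of \(\prod_w(x-wb)\), whose nonleading coefficients are invariant elements of \(\Ann_S(E)\). Hence \(b^{|W|}\in\Delta\).

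\smallskip
\noindent\emph{Step 2: \(\sqrt\Delta\subset\psi(J)S\).}
The ideal \(\psi(J)S\) is radical, because \(\psi:S\to S\) is \'etale. Let \(a\in\partial_{w_0}(S)\), for the shifted operator. Lemma~\ref{lem:generation} and our assumption give
\[
a^{m+1}\cZ\subset S\,Z(U)=S\,Z_p=\cC'\otimes_{S,\psi}S.
\]
Thus \(a^{m+1}\) kills \(E\otimes_{S,\psi}S\). Since \(S\) is free over \(\psi(S)\), the annihilator of this module is \(\psi(\Ann_SE)S\). It follows that \(a\in\psi(J)S\). The automorphism \(\tau:H\mapsto H+\rho(H)\) is defined over \(\F_p\), fixes \(\psi(S)\) pointwise, and carries \(\partial^0_{w_0}(S)\) onto \(\partial_{w_0}(S)\). Hence \(\Delta\subset\psi(J)S\).

\smallskip
\noindent\emph{Step 3: comparison of degrees.}
Demazure's formula \cite[Prop.~3]{Demazure} reads
\[
\Bigl(\prod_{\alpha>0}h_\alpha\Bigr)\partial^0_{w_0}=\sum_{w\in W}(-1)^{\ell(w)}w.
\]
By Minkowski's lemma, \(W\) acts faithfully on \(\fh/p\fh\) for odd \(p\). Linear independence of automorphisms then gives \(\Delta\ne0\), so \(J\ne0\) by Step 2. Let \(d\) be the least degree of a nonzero element of \(J\).

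The monomials \(b_j\) with all exponents less than \(p\) form a basis of \(S\) over \(\psi(S)\), and
\[
\deg\sum_j\psi(c_j)b_j=\max_j\,(p\deg c_j+\deg b_j).
\]
So every nonzero element of \(\psi(J)S\) has degree at least \(pd\). Steps 1 and 2 give \(J\subset\psi(J)S\), which forces \(d=0\). Thus \(J=S\), and \(\Delta=S\) by Step 1. By homogeneity, \(1\in\partial^0_{w_0}(S)\), and so \(p\nmid t\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGG} I.~N. Bernstein, I.~M. Gelfand and S.~I. Gelfand, \emph{Schubert cells and cohomology of the spaces \(G/P\)}, Russian Math. Surveys \textbf{28} (1973), no.~3, 1--26.

\bibitem{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. (2) \textbf{167} (2008), 945--991.

\bibitem{Braun} A.~Braun, \emph{The center of the enveloping algebra of the \(p\)-Lie algebras \(\mathfrak{sl}_n\), \(\mathfrak{pgl}_n\), \(\mathfrak{psl}_n\), when \(p\) divides \(n\)}, J. Algebra \textbf{504} (2018).

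\bibitem{BG} K.~A. Brown and I.~Gordon, \emph{The ramification of centres: Lie algebras in positive characteristic and quantised enveloping algebras}, Math. Z. \textbf{238} (2001), 733--779.

\bibitem{Demazure} M.~Demazure, \emph{Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. \textbf{21} (1973), 287--301.

\bibitem{HS} T.~Holm and R.~Sjamaar, \emph{Torsion and abelianization in equivariant cohomology}, Transform. Groups \textbf{13} (2008), 585--615.

\bibitem{Jantzen} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{KW} V.~Kac and B.~Weisfeiler, \emph{Coadjoint action of a semi-simple algebraic group and the center of the enveloping algebra in characteristic \(p\)}, Indag. Math. \textbf{38} (1976), 136--151.

\bibitem{KK} B.~Kostant and S.~Kumar, \emph{The nil Hecke ring and cohomology of \(G/P\) for a Kac--Moody group \(G\)}, Adv. Math. \textbf{62} (1986), 187--237.

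\bibitem{MT} R.~Mamani-Velasco and A.~Tikaradze, \emph{Center and derivations of generalized Weyl algebras over \(\Z/p^n\Z\)}, arXiv:2606.04183.

\bibitem{MR} I.~Mirkovi\'c and D.~Rumynin, \emph{Centers of reduced enveloping algebras}, Math. Z. \textbf{231} (1999), 123--132.

\bibitem{Shi} Y.~Shi, \emph{Harish-Chandra isomorphism over arbitrary base rings}, arXiv:2611.26401.

\bibitem{SV} A.~Stewart and V.~Vologodsky, \emph{On the center of the ring of differential operators on a smooth variety over \(\Z/p^n\Z\)}, Compos. Math. \textbf{149} (2013), 63--80.

\bibitem{Tikaradze} A.~Tikaradze, \emph{Hochschild cohomology of deformation quantizations over \(\Z/p^n\Z\)}, arXiv:1412.1147.

\bibitem{Totaro} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. \textbf{167} (2018), 1573--1621.

\bibitem{Veldkamp} F.~D. Veldkamp, \emph{The center of the universal enveloping algebra of a Lie algebra in characteristic \(p\)}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{5} (1972), 217--240.

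\end{thebibliography}

\end{document}
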